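\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{prop}{Proposition}
\newtheorem{thm}{Theorem}
\newtheorem{lm}{Lemma}
\newtheorem{cor}{Corollary}
\newtheorem{conj}{Conjecture}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cY}{\mathcal Y}

\title{Hypothesis K for Exponents One Less Than a Prime}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\section{Introduction}
Let $r_k(n)$ be the number of solutions of $x_1^k+\dots+x_k^k=n$ in
non-negative integers. Our goal is the following bound.

\begin{thm}[Hypothesis K for $k=p-1$]\label{K}
Suppose that $k+1$ is prime. Then for every $\epsilon>0$ and all $n\ge1$,
$$r_k(n)=O_{k,\epsilon}(n^{\epsilon}).$$
In particular, $n$ is a sum of four fourth powers in
$O_\epsilon(n^\epsilon)$ ways.
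\end{thm}

The Diophantine input is the Bombieri--Lang conjecture, which was recently
proved in the preprint \cite{O}. We use only its weak form
(Theorem \ref{BL} below), and we use it as a black box. Our constants are
ineffective.

Theorem \ref{K} settles the cases $k=4,6,10,12,16,18,\dots$ of a problem
that Hardy and Littlewood \cite{HL} raised in 1925, in their work on
Waring's problem:

\begin{conj}[Hypothesis K]
For fixed $k\ge2$ and $\epsilon>0$, one has $r_k(n)=O(n^\epsilon)$.
\end{conj}

For $k=2$ this follows from the divisor bound. For $k=3$ it is false:
Mahler's identity \cite{M}
$$(9t^4)^3+(3tu^3-9t^4)^3+(u^4-9t^3u)^3=u^{12}$$
gives $r_3(u^{12})\gg u$. To our knowledge, no case with $k\ge4$ had been
decided. Erd\H os \cite{Er} showed that $r_k(n)$ exceeds
$\exp(c_k\log n/\log\log n)$ infinitely often, and he expected the
hypothesis to fail for all $k\ge4$ (see \cite{Bl}). For $k=4$ the best
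earlier upper bound we know is $n^{1/2+\epsilon}$. One gets it by fixing
two variables, and Marmon's estimate \cite{Ma} by the determinant method has
the same exponent in this case.

Mahler's solutions lie on a curve parametrized by polynomials. When $k$ is
even there are no such curves over $\Q$. However, a subvariety of higher
dimension can have many integer points even though its real locus is compact,
as the sphere $x^2+y^2+z^2=n$ does. The difficulty is to rule out all
subvarieties of this kind without classifying them. We do so by showing that
each of them can be detected at infinity.

For a closed subset $V\subset\A^s$, let $\bar V$ be its closure in $\PP^s$
and put $V_\infty=\bar V\cap H_\infty$, where $H_\infty=\PP^{s-1}$ is the
hyperplane at infinity. Let $N(V,B)$ be the number of points
$x\in V\cap\Z^s$ with $\max|x_i|\le B$.

\begin{thm}[Counting Theorem]\label{count}
Let $V\subset\A^s_\Q$ be defined by polynomials of degree at most $d$.
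Assume that $V_\infty$ contains no rationally connected subvariety defined
over $\Q$. Then for all $\epsilon>0$ and $B\ge1$,
$$N(V,B)\le C(s,d,\epsilon)\,B^\epsilon .$$
\end{thm}

Here rational connectedness is meant geometrically, and a point counts as
rationally connected. Thus Mahler's curve is detected by its rational point
at infinity, and the sphere by the conic $x^2+y^2+z^2=0$. By a theorem of
Esnault \cite{Es}, the reduction modulo $p$ of a rationally connected
projective variety always has an $\F_p$-point. The form
$x_1^{p-1}+\dots+x_{p-1}^{p-1}$ has no nontrivial zero in $\F_p$, and so
Theorem \ref{K} follows from Theorem \ref{count}.

Three earlier ideas enter the proof of the Counting Theorem. The first is the
use of fibered powers to make the Bombieri--Lang conjecture uniform, due to
Caporaso, Harris and Mazur \cite{CHM} and developed in \cite{Ha,AV,A}. The
second is to count integer points by cutting a variety into linear slices of
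general type, as Ben-Porath \cite{BP} does to count polynomials with a given
Galois group. We slice a high power of the variety, where two cuts suffice
however many factors there are. The third is to find geometrically
irreducible subvarieties as minimal log canonical centers, as in the work of
Koll\'ar \cite{K2} and Hogadi and Xu \cite{HX} on degenerations.

Section 2 collects what we need about rational points in families. Sections 3
and 4 are geometric, and treat the two sides of a dichotomy for affine
varieties. If the log canonical divisor is not pseudo-effective, there is a
rationally connected variety at infinity. If it is pseudo-effective, the
powers of the variety have codimension two slices of general type. Section 5
proves Theorems \ref{count} and \ref{K}, and Section 6 gives further
consequences.

\vskip.2in
All ground fields of varieties have characteristic zero, and varieties are
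geometrically integral. A variety is of general type, or rationally connected,
if a smooth projective model of it is so over the algebraic closure. We write
$X^N_T$ for the $N$-fold fiber product of $X$ over $T$.

\section{Rational Points in Families}
We start with the two theorems on which this section rests.

\begin{thm}[Bombieri--Lang]\label{BL}
If $W$ is a positive dimensional variety of general type over a number field
$L$, then $W(L)$ is not Zariski dense in $W$.
\end{thm}

This is contained in \cite[Theorems C(i) and 14.1]{O}. A formalized proof of a
uniform version has been announced by Alp\"oge and collaborators; see
\cite[Theorem 2.16]{BP}.

\begin{thm}[Fibered Power Theorem]\label{FP}
Let $X\to T$ be a dominant morphism of complex varieties whose generic fiber
is a positive dimensional variety of general type. Then for some $N$ there is
a dominant rational map from the main component of $X^N_T$ to a positive
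dimensional variety of general type.
\end{thm}

This was proved for families of curves in \cite{CHM}, for surfaces by Hassett
\cite{Ha}, and in general by Abramovich \cite{A}. If $X\to T$ is defined over
$\Q$, then by spreading out and specializing we may take the rational map and
its target to be defined over a number field. Theorem \ref{BL} then shows that
the rational points of the main component of $X^N_T$ are not Zariski dense.

To apply this, we need to pass from large sets of points to dense subsets of
fibered powers. We use an elementary count.

\begin{lm}\label{zeros}
Let $Y\subset\A^s$ be a variety over $\bar\Q$ and $\Sigma\subset Y$ a finite
set. Suppose that each polynomial of degree at most $e$ which is not
identically zero on $Y$ has at most $M$ zeros in $\Sigma$. Then each
polynomial $G$ of degree at most $e$ which is not identically zero on $Y^N$
has at most $NM|\Sigma|^{N-1}$ zeros in $\Sigma^N$.
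\end{lm}

Choose $(y_1,\dots,y_N)\in Y^N$ at which $G$ does not vanish. For all but $M$
points $x\in\Sigma$ we have $G(x,y_2,\dots,y_N)\ne0$, so that $G(x,\cdot)$ is
not identically zero on $Y^{N-1}$. By induction on $N$, the number of zeros is
at most $M|\Sigma|^{N-1}+(N-1)M|\Sigma|^{N-1}$. $\square$

\medskip
A sequence of points $t_j$ on a variety is {\em generic} if each proper closed
subset contains $t_j$ for only finitely many $j$.

\begin{lm}\label{extract}
Let $V_j\subset\A^s_\Q$ be a sequence of closed subsets defined by polynomials
of bounded degree. Let $\Sigma_j\subset V_j(\Q)$ be finite sets and $w_j\ge1$
real numbers such that $|\Sigma_j|/w_j\to\infty$. After passing to a
subsequence, we can find an affine variety $T$ over $\Q$, a generic sequence
$t_j\in T(\Q)$, and a flat family
$$\bar\cY\subset T\times\PP^s$$
of positive dimensional projective varieties, none contained in $H_\infty$,
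with the following properties. Put $\cY=\bar\cY\cap(T\times\A^s)$, let $Y_j$
be the fiber of $\cY$ over $t_j$, and let $\Sigma'_j=\Sigma_j\cap Y_j$. Then:
\begin{enumerate}
\item $Y_j\subset V_j$ and $|\Sigma_j'|/w_j\to\infty$.
\item For each $N\ge1$ and each dense open subset $U\subset\cY^N_T$, the
proportion of the points of $\{t_j\}\times(\Sigma'_j)^N$ which lie in $U$
tends to $1$.
\end{enumerate}
\end{lm}

By B\'ezout's theorem, the irreducible components of $V_j$ over $\bar\Q$ are
bounded in number and degree. So along some subsequence there are irreducible
closed subsets $Y_j\subset (V_j)_{\bar\Q}$, of a common dimension $m$ and of
degree at most some $\delta$, such that $|\Sigma_j\cap Y_j|/w_j\to\infty$.
Among all such choices, take one with $m$ as small as possible. Since
$w_j\ge1$, we have $m\ge1$. Put $\Sigma'_j=\Sigma_j\cap Y_j$. We claim:
\begin{quote}
$(*)$ For each $e$ there is a constant $M_e$ such that, for all $j$, a
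polynomial over $\bar\Q$ of degree at most $e$ which is not identically zero
on $Y_j$ has at most $M_ew_j$ zeros in $\Sigma_j'$.
\end{quote}
Indeed, the zero set of such a polynomial on $Y_j$ has a bounded number of
components, each of bounded degree and of dimension $m-1$. If $(*)$ failed,
suitable components would contradict the minimality of $m$.

Suppose that a Galois conjugate $Y_j^\sigma$ differs from $Y_j$. Since
$Y_j^\sigma$ is cut out as a set by polynomials of degree at most $\delta$,
one of these is not identically zero on $Y_j$. It vanishes on all of
$\Sigma'_j$, because these points are rational. By $(*)$ this happens for only
finitely many $j$. So we may assume that each $Y_j$ is defined over $\Q$.

Subvarieties of $\PP^s$ of bounded degree have finitely many Hilbert
polynomials. Hence the $\bar Y_j$ define rational points $t_j$ on a Hilbert
scheme of finite type over $\Q$. Let $T$ be a minimal closed subset containing
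$t_j$ for infinitely many $j$, with its reduced structure, and keep only those
$j$. Then $T$ is irreducible and the sequence $t_j$ is generic in it. As $T$
has dense rational points, it is geometrically integral. Let $\bar\cY\to T$ be
the universal family. The locus where its fibers are geometrically integral
and not contained in $H_\infty$ is open and nonempty. We replace $T$ by a
nonempty affine open subset of this locus, which loses finitely many $j$. This
gives the first property.

The scheme $\cY^N_T$ is flat over $T$ with geometrically integral fibers, so
it is a closed subvariety of $T\times\A^{sN}$. Given $U$, choose a polynomial
$G$ with coefficients in $\mathcal O(T)$ which vanishes on
$\cY^N_T\setminus U$ but not on all of $\cY^N_T$. Let $e$ be its degree. As
the sequence $t_j$ is generic, $G(t_j,\cdot)$ is not identically zero on
$Y_j^N$ for large $j$. By $(*)$ and Lemma \ref{zeros}, the proportion of
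$(\Sigma_j')^N$ on which it vanishes is at most $NM_ew_j/|\Sigma'_j|$, and
this tends to zero. $\square$

\medskip
We can now derive the uniform statement that we need. Results of this type are
known (see \cite{AV} and \cite[Proposition 3.6]{BP}); we give a proof to show
that Theorem \ref{BL} suffices.

\begin{prop}\label{uniform}
Let $f:X\to S$ be a dominant morphism of affine varieties over $\Q$ whose
generic fiber is a positive dimensional variety of general type. Then there
are a dense open subset $U\subset X$ and a constant $M$ such that each fiber
of $U(\Q)\to S(\Q)$ has at most $M$ elements.
\end{prop}

Suppose not. Embed $X$ as a closed subset of some $\A^s$. The fibers of $f$
over rational points are then defined by polynomials of bounded degree. List
the proper closed subsets of $X$ defined over $\Q$ as $F_1,F_2,\dots$. By
assumption, some fiber $V_j$ contains a set $\Sigma_j$ of $j$ rational points
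outside $F_1\cup\dots\cup F_j$. Apply Lemma \ref{extract} with $w_j=1$.

By the second property in that lemma, the union of the sets
$\{t_j\}\times(\Sigma'_j)^N$ is dense in $\cY^N_T$ for every $N$. Taking
$N=1$, we see that the projection $\cY\to\A^s$ maps $\cY$ into $X$. The image
lies in no $F_i$, so $\cY\to X$ is dominant. Taking $N=2$, we see that the two
resulting maps $\cY^2_T\to S$ agree. Thus each fiber of $\cY\to T$ lies in a
fiber of $f$.

We claim that the generic fiber of $\cY\to T$ is of general type. Choose a
complex point of $\cY$ lying over its generic point, and let $t,x,u$ be its
images in $T,X,S$. The fiber $X_u$ is of general type and is defined over the
algebraic closure $k_0$ of $\Q(u)$. The point $x$ lies in no proper closed
subset of $X_u$ defined over $k_0$. It is a standard fact that a positive
dimensional subvariety through such a point is of general type. (Spread it out
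over $k_0$ to a covering family, and restrict to a very general linear section
of the base so that the total space is generically finite over $X_u$. This
total space is of general type, and by adjunction so are its general fibers.)
Applying this to $\cY_t\subset X_u$ proves the claim.

Since $\cY^N_T$ has dense rational points for every $N$, we have contradicted
Theorems \ref{BL} and \ref{FP}. $\square$

\section{Rationally Connected Varieties at Infinity}
In this section and the next, $K$ is a finitely generated field and
$Y\subset\A^s_K$ is a closed subvariety of positive dimension. We fix a
resolution
$$\pi:W\longrightarrow\bar Y$$
over $K$, with $W$ smooth and projective, such that
$D=(\pi^*H_\infty)_{\rm red}$ has simple normal crossings. Here we treat the
case in which $K_W+D$ is not pseudo-effective.

\begin{prop}\label{RC}
Assume that $K_W+D$ is not pseudo-effective. Then there are a smooth
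projective rationally connected variety $R$ over the function field $K(Y)$ and
a morphism $R\to(Y_\infty)_{K(Y)}$ over $K(Y)$.
\end{prop}

The point is that no algebraic extension of $K(Y)$ is needed. We therefore
have to make a canonical choice of subvariety, and this is supplied by a well
known property of log Fano pairs. Our terminology is that of \cite{KM}.

\begin{lm}\label{center}
Let $(\Phi,\Delta)$ be a projective dlt pair over an algebraically closed
field. Assume that $\Delta$ is reduced and nonzero and that $-(K_\Phi+\Delta)$
is ample. Then $(\Phi,\Delta)$ has a unique minimal log canonical center, and
this center is rationally connected.
\end{lm}

The components of $\Delta$ are log canonical centers, so a minimal center $Z$
exists. If $Z'$ is any union of centers, with its reduced structure, then
$H^1(\Phi,\mathcal I_{Z'})=0$ by the vanishing theorem of Ambro and Fujino
\cite[Theorem 11.1]{F}. Hence $Z'$ is connected, and in particular any two
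centers meet. An intersection of centers is a union of centers
\cite[Theorem 9.1]{F}, so $Z$ is the only minimal one.

By adjunction for dlt pairs \cite[Theorems 4.16 and 4.19]{K3}, $Z$ is normal
and
$$(K_\Phi+\Delta)|_Z\sim_\Q K_Z+\Delta_Z,$$
where $(Z,\Delta_Z)$ is klt because $Z$ is minimal. So $(Z,\Delta_Z)$ is a
projective klt pair with $-(K_Z+\Delta_Z)$ ample. By Zhang's theorem \cite{Z},
$Z$ is rationally connected. $\square$

\medskip
We prove Proposition \ref{RC} in three steps. We construct a Mori fiber space,
then a valuation with rationally connected residue field, and finally we show
that this valuation is centered at infinity.

For the first step we use \cite[Corollary 1.3.3]{BCHM}, which holds over
non-closed fields of characteristic zero (see \cite{P,LM}). Choose an ample
$\Q$-divisor $A$ so small that $K_W+D+A$ is not pseudo-effective. The divisor
$D+A$ is $\Q$-linearly equivalent to a klt boundary, so the minimal model
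program for $K_W+D+A$ with scaling of $A$ ends with a Mori fiber space. Each
ray occurring in it is negative on $K+D+A$ and trivial on $K+D+\lambda A$ for
some $\lambda>1$. It is therefore positive on $A$ and negative on $K+D$. We
obtain, over $K$, a diagram
$$W\dashrightarrow W'\stackrel{g}{\longrightarrow}S$$
with the following properties, where $D'$ is the transform of $D$:
\begin{enumerate}
\item $W\dashrightarrow W'$ is a composition of $(K+D)$-negative divisorial
contractions and flips. In particular $(W',D')$ is dlt
\cite[Corollary 3.44]{KM}, and every prime divisor of $W'$ is the transform of
one on $W$.
\item $g_*\mathcal O_{W'}=\mathcal O_S$, $\dim S<\dim W'$, and
$-(K_{W'}+D')$ is $g$-ample.
\end{enumerate}
Let $L=K(S)$, let $\Phi$ be the generic fiber of $g$, and let
$\Delta=D'|_\Phi$. Then $\Phi$ is a normal projective variety over $L$, the
pair $(\Phi,\Delta)$ is geometrically dlt, and $-(K_\Phi+\Delta)$ is ample.

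We claim that $\Delta\ne0$. On $W$ the coordinate functions $x_1,\dots,x_s$
have poles only along $D$, so on $W'$ they have poles only along $D'$. If
$\Delta$ were zero they would be regular on $\Phi$, and would therefore lie in
$L$. But they generate $K(Y)$ over $K$, and $K(Y)\ne L$.

For the second step, apply Lemma \ref{center} over $\bar L$. By uniqueness,
the minimal center is Galois invariant. So it descends to a rationally
connected subvariety $Z\subset\Phi$ over $L$, of codimension $c\ge1$ say.
Because the pair is dlt, $\Phi$ is smooth at the generic point of $Z$, and
over $\bar L$ exactly $c$ components of $\Delta$ pass through this point,
meeting transversally. Let $E$ be the divisor dominating $Z$ in the blow-up of
$Z$; if $c=1$, this means $E=Z$. Over $L$, the variety $E$ is birational to
$Z\times\PP^{c-1}$, so it is rationally connected. It defines a divisorial
valuation $v$ of $K(Y)$, trivial on $L$, with residue field $L(E)$ and
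discrepancy
$$a(v,W',D')=(c-1)-c=-1 .$$

For the third step, recall that discrepancies do not decrease in the minimal
model program \cite[Lemma 3.38]{KM}. Hence $a(v,W,D)\le-1$. Since $W$ is
smooth, a divisorial valuation whose center is not contained in $D$ has
non-negative discrepancy. So the center of $v$ on $W$ lies in $D$, and its
center on $\bar Y$ lies in $Y_\infty$. This gives a $K$-morphism
$\operatorname{Spec}L(E)\to Y_\infty$, that is, a rational map
$$E\dashrightarrow(Y_\infty)_L$$
over $L$. Choose a smooth projective model of $E$ on which this map is a
morphism, and extend scalars from $L$ to $K(Y)$. The result is the required
variety $R$. $\square$

\section{Slices of Powers are of General Type}
We keep the notation of the previous section and turn to the other case. What
matters in the next statement is that the number of linear forms does not
depend on $N$.

\begin{prop}\label{slice}
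Assume that $K_W+D$ is pseudo-effective, and let $N\ge3$. Then there is a
linear map $\ell:\A^{sN}\to\A^2$ with integer coefficients such that
$\ell:Y^N\to\A^2_K$ is dominant and its generic fiber is a positive
dimensional variety of general type.
\end{prop}

Fix an embedding of $K$ in $\C$ and work over $\C$. Let $D_N$ be the sum of
the pullbacks of $D$ to $W^N$. It has simple normal crossings, and
$K_{W^N}+D_N$ is pseudo-effective, being a sum of pullbacks of $K_W+D$. The
complement $W^\circ=(W\setminus D)^N$ of $D_N$ is proper and birational over
$Y^N\subset\A^{sN}$.

Choose a smooth projective variety $\tilde W$ and a birational morphism
$\mu:\tilde W\to W^N$, which is an isomorphism over $W^\circ$, such that
$\tilde D=\tilde W\setminus W^\circ$ is a simple normal crossings divisor and
$W^\circ\to\A^{sN}$ extends to a morphism
$$\rho:\tilde W\longrightarrow\PP^{sN}.$$
The pair $(W^N,D_N)$ is log canonical and all exceptional divisors of $\mu$
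lie in $\tilde D$. Therefore
$$K_{\tilde W}+\tilde D-\mu^*(K_{W^N}+D_N)$$
is effective, and $K_{\tilde W}+\tilde D$ is pseudo-effective.

Let $H$ be the pullback by $\rho$ of the hyperplane at infinity. It is big,
because $\rho$ is birational onto its image. Since $W^\circ$ is proper over
$\A^{sN}$, we have $\rho^{-1}(\A^{sN})=W^\circ$. So $H$ is an effective
Cartier divisor with support $\tilde D$, and $H\ge\tilde D$. It follows that
$$K_{\tilde W}+2H=(K_{\tilde W}+\tilde D)+(H-\tilde D)+H$$
is big. Write it, up to $\Q$-linear equivalence, as $A+P$ with $A$ ample and
$P$ effective.

Now let $\Lambda=\{\ell=c\}$ be a general affine subspace of codimension two
in $\A^{sN}$, and put $\Gamma=\rho^{-1}(\bar\Lambda)$. As $\dim Y^N\ge3$,
Bertini's theorems show that $\Gamma$ is smooth and irreducible, of
codimension two in $\tilde W$. It is not contained in $\tilde D$, in the
support of $P$, or in the exceptional locus of $\rho$. Hence $Y^N\cap\Lambda$
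is irreducible and birational to $\Gamma$, and
$$K_\Gamma=(K_{\tilde W}+2H)|_\Gamma\sim_\Q A|_\Gamma+P|_\Gamma$$
is big.

These conclusions hold for all $(\ell,c)$ in a dense open subset of
$\C^{2sN}\times\C^2$. Integer matrices are Zariski dense, so this subset
contains a pair in which $\ell$ is integral and the two coordinates of $c$ are
algebraically independent over $K$. For this pair, $Y^N\cap\Lambda$ is
obtained from the generic fiber of $\ell:Y^N\to\A^2_K$ by extension of
scalars. That fiber is reduced because $Y^N$ is, so it is a variety of general
type. $\square$

\section{Proof of the Main Theorems}
We first prove the Counting Theorem. Fix $s$, $d$ and $\epsilon$, and suppose
that no constant $C$ works. Then there are closed subsets $V_j$ satisfying the
hypotheses, and numbers $B_j\ge1$, with $N(V_j,B_j)/B_j^\epsilon\to\infty$.
Let $\Sigma_j$ be the set of points counted by $N(V_j,B_j)$, and apply
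Lemma \ref{extract} with $w_j=B_j^\epsilon$. Let $K=\Q(T)$ and let $Y$ be the
generic fiber of $\cY\to T$. Choose $(W,D)$ as in Section 3.

Suppose first that $K_W+D$ is not pseudo-effective. The field $K(Y)$ is the
function field of $\cY$. So the variety given by Proposition \ref{RC} spreads
out to a smooth projective family $\mathcal R\to U$ over a dense open subset
$U\subset\cY$, together with a morphism
$$\mathcal R\longrightarrow\bar\cY\cap(T\times H_\infty)$$
over $T$. All of this is defined over $\Q$. Rational connectedness is an open
condition in smooth projective families \cite[IV.3.11]{K1}, so we may assume
that all fibers of $\mathcal R\to U$ are rationally connected varieties.

By Lemma \ref{extract} with $N=1$, for large $j$ the set $U$ contains a
rational point lying over $t_j$. The fiber of $\mathcal R$ at this point is a
rationally connected variety over $\Q$, and it maps to
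$(Y_j)_\infty\subset(V_j)_\infty$. Its image is a rationally connected
subvariety of $(V_j)_\infty$ defined over $\Q$, contrary to hypothesis.

So $K_W+D$ is pseudo-effective. Fix an integer $N\ge\max(3,2/\epsilon)$ and
take $\ell$ from Proposition \ref{slice}. The morphism
$$\cY^N_T\longrightarrow T\times\A^2,\qquad
(t,x_1,\dots,x_N)\longmapsto(t,\ell(x_1,\dots,x_N))$$
has the same generic fiber as $\ell:Y^N\to\A^2_K$. Hence
Proposition \ref{uniform} applies to it, and gives a dense open subset
$U\subset\cY^N_T$ and a constant $M$.

By Lemma \ref{extract}, for large $j$ at least half of the points of
$\{t_j\}\times(\Sigma'_j)^N$ lie in $U$. At these points the two coordinates
of $\ell$ are integers of absolute value at most $aB_j$, where $a\ge1$ depends
only on $\ell$. So $\ell$ takes at most $9a^2B_j^2$ values on them, and it
takes each value at most $M$ times. Therefore
$$\tfrac12|\Sigma'_j|^N\le 9a^2MB_j^2\le 9a^2Mw_j^N .$$
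This contradicts $|\Sigma'_j|/w_j\to\infty$, and Theorem \ref{count} is
proved. $\square$

\medskip
To check the hypothesis of the Counting Theorem we reduce modulo a prime,
using the following result \cite[Corollary 1.2]{Es}.

\begin{thm}[Esnault]\label{Esn}
Let $R$ be a smooth projective variety over $\Q_p$ whose geometric $l$-adic
cohomology, for a prime $l\ne p$, is supported in codimension at least one in
every positive degree. Then every flat projective model of $R$ over $\Z_p$ has
an $\F_p$-point.
\end{thm}

The model is not assumed to be regular. A rationally connected variety
satisfies the hypothesis: its Chow group of zero-cycles is $\Z$ over every
algebraically closed extension field, so the decomposition of the diagonal
\cite{BS} applies.

\begin{thm}[Anisotropic Equations]\label{aniso}
Let $f_1,\dots,f_r\in\Z[x_1,\dots,x_s]$ be nonconstant polynomials of degree
at most $d$, and let $F_i$ be the homogeneous part of $f_i$ of top degree.
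Assume that for some prime $p$ the $F_i$ have no common zero in
$\F_p^s\setminus\{0\}$. Then for all $\epsilon>0$ and $B\ge1$ the system
$f_1=\dots=f_r=0$ has at most $C(s,d,\epsilon)B^\epsilon$ integer solutions
with $\max|x_i|\le B$.
\end{thm}

Let $V$ be the zero set of the $f_i$. The forms $F_i$ vanish on $V_\infty$.
Suppose that $V_\infty$ contains a rationally connected subvariety defined
over $\Q$. Resolving its singularities and extending scalars, we get a smooth
rationally connected variety $R\subset\PP^m_{\Q_p}$ and a morphism
$R\to\PP^{s-1}$ on whose image the $F_i$ vanish. Let $\mathcal R$ be the
closure of its graph in $(\PP^m\times\PP^{s-1})_{\Z_p}$. This is a flat
projective model of $R$, and the $F_i$ vanish on it because they vanish on its
generic fiber. By Theorem \ref{Esn} it has an $\F_p$-point. The image of that
point in $\PP^{s-1}(\F_p)$ is a common zero of the $F_i$, which is impossible.
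So Theorem \ref{count} applies to $V$. $\square$

\medskip
Now we prove Theorem \ref{K}. Let $p=k+1$. For $x\in\F_p^k\setminus\{0\}$,
Fermat's little theorem shows that $x_1^k+\dots+x_k^k$ is the residue of the
number of nonzero coordinates of $x$. This number lies between $1$ and $p-1$,
so the sum is not zero. We may therefore apply Theorem \ref{aniso} to
$x_1^k+\dots+x_k^k-n$ with $B=n^{1/k}$. The constant does not depend on $n$,
and we obtain
$$r_k(n)\le C(k,k,\epsilon)\,n^{\epsilon/k}.\qquad\square$$

\section{Consequences of the Counting Theorem}
Write $r_{k,s}(n)$ for the number of representations of $n$ as a sum of $s$
$k$th powers of non-negative integers.

\begin{cor}
Let $\epsilon>0$.
\begin{enumerate}
\item If $k+1$ is prime and $s\ge k$, then
$r_{k,s}(n)=O_{k,s,\epsilon}(n^{s/k-1+\epsilon})$.
\item If some prime $p>s$ has $p-1$ dividing $k$, then
$r_{k,s}(n)=O_{k,\epsilon}(n^\epsilon)$.
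\end{enumerate}
\end{cor}

For the first part, fix $s-k$ of the variables and apply Theorem \ref{K}. For
the second, Fermat's little theorem again shows that Theorem \ref{aniso}
applies. $\square$

\medskip
The exponent $s/k-1$ cannot be lowered, as one sees by averaging over $n$. The
second part covers sums of four $k$th powers whenever $k$ is divisible by $4$
or by $6$. For these, the bound of \cite{Ma} is
$n^{1/k+2/k^{3/2}+\epsilon}$.

In every degree, many forms satisfy the analogue of Hypothesis K.

\begin{cor}
Let $k\ge2$. A positive proportion of the integral forms $F$ of degree $k$ in
$k$ variables, ordered by their largest coefficient, have the following
property. For every integer $n$, the equation $F(x)=n$ has
$O_{k,\epsilon}(B^\epsilon)$ integer solutions with $\max|x_i|\le B$.
\end{cor}

Theorem \ref{aniso} applies whenever $F$ is congruent modulo $2$ to the norm
form of $\F_{2^k}$ over $\F_2$. $\square$

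\medskip
The hypothesis of the Counting Theorem can also hold for global reasons.

\begin{cor}
Let $F$ be a nonsingular integral ternary form of degree $k\ge3$ with no
nontrivial rational zero. For every integer $n$, the equation $F(x)=n$ has
$O_{k,\epsilon}(B^\epsilon)$ integer solutions with $\max|x_i|\le B$.
\end{cor}

The curve at infinity has positive genus and no rational point, so it contains
no rationally connected subvariety defined over $\Q$. $\square$

\medskip
For example, the analogue of Hypothesis K holds for Selmer's cubic
$3x^3+4y^3+5z^3$, although it fails for $x^3+y^3+z^3$.

We do not decide Hypothesis K for the remaining exponents. By the Counting
Theorem, it can fail for a given $k$ only if the Fermat hypersurface
$x_1^k+\dots+x_k^k=0$ contains a rationally connected subvariety defined over
$\Q$. For odd $k$ this hypersurface has rational points, so we learn nothing.
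For even $k$ such a subvariety would have positive dimension and no real
points. When $k+1$ is composite we do not know whether one exists; the first
case is $k=8$.

\end{document}
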